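# Collapsing of the Chern–Ricci flow on elliptic and Inoue surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the long-time behaviour of the normalized Chern–Ricci flow on minimal properly elliptic surfaces and Inoue surfaces, for every initial Hermitian metric. Away from singular fibres the flow converges smoothly and its scalar curvature tends to $-1$. It converges globally in the Gromov–Hausdorff sense. However, for generic Gauduchon data the Chern curvature grows exactly like $e^{t/2}$, and for non-Gauduchon data the limit depends on the initial metric. This settles four conjectures of Tosatti and Weinkove, in part negatively.

## 1. Introduction

Write $dd^c=i\partial\bar\partial$. The normalized Chern–Ricci flow is

$$\partial_t\omega=-\operatorname{Ric}(\omega)-\omega,\qquad \omega(0)=\omega_0, \tag{1.1}$$

where $\operatorname{Ric}(\omega)=-dd^c\log\det g$. We write $R=\operatorname{tr}_\omega\operatorname{Ric}$, $\Delta=\operatorname{tr}_\omega dd^c$, and $\operatorname{Rm}$ for the Chern curvature tensor. A metric $\omega_0$ on a surface is *Gauduchon* if $dd^c\omega_0=0$.

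We consider three types of compact complex surface $X$. On each, (1.1) exists for all time.

- **(B)** An elliptic bundle $f:X\to\Sigma$ over a curve of genus at least $2$.
- **(K)** A Kähler minimal properly elliptic surface $f:X\to\Sigma$, with arbitrary singular and multiple fibres.
- **(I)** An Inoue surface of type $S_M$ or $S^+$, with its smooth fibration $f:X\to\Sigma=S^1$.

Every minimal properly elliptic surface and every Inoue surface has a finite unramified cover of one of these types [TW, AT]. Let $\Sigma^\circ$ be the set of regular values of $f$, and put $X^\circ=f^{-1}(\Sigma^\circ)$. Thus $X^\circ=X$ in cases (B) and (I).

The *leaves* are the smooth fibres in cases (B) and (K). In case (I) they are the leaves of the canonical holomorphic foliation, each of which is dense in a fibre of $f$. A function is *basic* if it is pulled back from $\Sigma^\circ$.

### The conjectures and previous results

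Tosatti and Weinkove [TW] made the following conjectures.

- **Conjecture 4.2** (type B, $\omega_0$ Gauduchon). The flow converges to the Kähler–Einstein metric of $\Sigma$, smoothly and in the Gromov–Hausdorff sense, with bounded Chern curvature.
- **Conjecture 4.3** (type K, $\omega_0$ Gauduchon). On $X^\circ$ the flow converges locally smoothly to the twisted Kähler–Einstein metric of Song–Tian [ST1], with locally bounded Chern curvature. The rescaled fibre metrics converge smoothly to flat metrics.
- **Conjecture 4.4** (type K, $\omega_0$ Gauduchon). The diameter is bounded, and the Gromov–Hausdorff limit is the metric completion of $\Sigma^\circ$.
- **Conjecture 4.5** (type I, $\omega_0$ arbitrary; see also [FTWZ]). (1) The flow converges uniformly to the standard form $\omega_\infty$. (2) The convergence is smooth. (3) The Chern curvature is bounded.

For Kähler $\omega_0$, Conjectures 4.2–4.4 are known; see [STZ] and the references in [TW]. For non-Kähler $\omega_0$, the best previous results I know are these.

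- In case (B), Tosatti–Weinkove–Yang [TWY] proved $C^0$ and Gromov–Hausdorff convergence for Gauduchon data, with $-C\le R\le Ce^{t/2}$. Even boundedness of $R$ was left open [SW].
- In case (I), Fang–Tosatti–Weinkove–Zheng [FTWZ] proved $C^0$ and Gromov–Hausdorff convergence after a conformal change of $\omega_0$. Angella–Tosatti [AT] proved both for all Gauduchon data.
- Smooth convergence and bounded curvature were proved in [AT] for $\omega_0$ in the $\partial\bar\partial$-class of the explicit Tricerri–Vaisman metric $\omega_{TV}$.
- In case (K), Conjectures 4.3 and 4.4 were open. The analogue of Conjecture 4.4 for surfaces of general type, where there is no collapsing, was recently proved by Sun [Su].

### Results

In §2 we attach to $\omega_0$ two real $(1,1)$-forms on $X^\circ$. The form $\omega_B$ is closed and semipositive, with kernel tangent to the leaves. The form $\omega_F=\omega_0+dd^c\rho$ restricts to a flat metric on each leaf.

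**Theorem 1.** *Let $\omega_0$ be any Hermitian metric on a surface of type (B), (K) or (I). As $t\to\infty$:*

**(a)** *There are basic functions $\mu_t\to1$ in $C^\infty_{\rm loc}(X^\circ)$ such that*
$$\omega(t)=\mu_t\,\omega_B+e^{-t}\omega_F+O(e^{-2t})\quad\text{in }C^\infty_{\rm loc}(X^\circ).$$
*In particular $\omega(t)\to\omega_B$ locally smoothly, and $e^t\omega(t)\to\omega_F$ smoothly on each leaf.*

**(b)** *Locally uniformly on $X^\circ$, we have $|\operatorname{Ric}(\omega)+\omega_B|_{\omega}\to0$ and $R\to-1$. In cases (B) and (I) the rate is $O(e^{-\eta t})$ on $X$ for every $\eta<1$.*

**(c)** *The diameter of $(X,\omega(t))$ is bounded. The spaces $(X,\omega(t))$ converge in the Gromov–Hausdorff sense to the completion of $\Sigma^\circ$ in the metric induced by $\omega_B$. This completion is homeomorphic to $\Sigma$.*

**(d)** *If $\omega_0$ is Gauduchon, then $\omega_B$ is the limit predicted in the conjectures.*

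In the coordinates $(w,z)$ of §2 the leaves are $\{w=\text{const}\}$. There $\omega_B=\beta(w)\,i\,dw\wedge d\bar w$, and $\omega_F$ restricts to $\gamma(w)\,i\,dz\wedge d\bar z$ on the leaves. Put
$$\mathsf T=\partial_z(g_0)_{w\bar z}-\partial_w(g_0)_{z\bar z},\qquad \Theta=\frac{\sqrt2\,|\partial_{\bar z}\mathsf T|}{\sqrt{\beta\gamma^3}} .$$

**Theorem 2.** *In the same setting:*

**(a)** *Locally uniformly on $X^\circ$,*
$$|\operatorname{Rm}(\omega(t))|_{\omega(t)}=e^{t/2}\mu_t^{-1/2}\,\Theta+O(1).$$
*So the curvature is locally bounded if and only if $\partial_{\bar z}\mathsf T\equiv0$.*

**(b)** *For each $p\in X^\circ$, the Gauduchon metrics with $\Theta(p)>0$ are open and dense among all Gauduchon metrics.*

**(c)** *In case (I), if $\omega_0=h\,\omega_{TV}$ with $h>0$ basic and nonconstant, then $\omega_B\ne\omega_\infty$.*

Thus Conjecture 4.4 and all the convergence assertions of Conjectures 4.2 and 4.3 are true. The curvature bounds in Conjectures 4.2, 4.3 and 4.5(3) are false on every such surface. Conjecture 4.5(1) is false. Conjecture 4.5(2) holds for Gauduchon data, and for all data once $\omega_\infty$ is replaced by $\omega_B$. We make no claim about curvature on the singular fibres.

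### Method

Jian [J] proved that scalar curvature converges along the collapsing Kähler–Ricci flow. He measures the Ricci potential against the *limit* metric. The resulting function $u$ tends to zero and solves a heat equation whose source also tends to zero. He then chooses a shrinking envelope $A(t)$ and makes interior estimates relative to the positive quantity $A(t)-u$. This turns uniform decay, with no known rate, into decay of derivatives in the collapsing metric.

Section 4 uses his function $u$ and a similar envelope for the Hermitian flow, and proves decay of all derivatives of the potential. Jian's Bochner and Schwarz inequalities are not available, because the derivative of the torsion can have size $e^{t/2}$. We instead stretch the leaves, as in [GTZ, AT], and observe that the stretched background remains uniformly Lipschitz, although it is unbounded in $C^2$. This is enough for Schauder theory and for Y. Wang's parabolic version [W] of Savin's small perturbation theorem [Sa]. Savin's theorem was applied to collapsing Calabi–Yau metrics by Y. Li [L].

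Throughout, $C$ and $c$ denote positive constants independent of $t$.

## 2. The reference forms

There are a closed form $\chi\ge0$ with $\chi^2=0$ and a volume form $\Omega$ on $X$ such that $dd^c\log\Omega=\chi$.

- In case (B), $\chi$ is the pullback of the Kähler–Einstein metric of $\Sigma$.
- In case (K), the canonical bundle formula lets us take $\chi$ to be the pullback of a Kähler form on $\Sigma$.
- In case (I), $X$ is a quotient of $\mathbb H\times\mathbb C$, with coordinates $(w,z)$. The map $f$ is induced by $y=\operatorname{Im}w$. We take $\Omega=\omega_{TV}^2$ and $\chi=\omega_\infty$, a constant multiple of $y^{-2}\,i\,dw\wedge d\bar w$.

### Charts

We cover $X^\circ$ by local biholomorphisms $D\times\mathbb C\to X^\circ$, where $D$ is a small disc and each $\{w\}\times\mathbb C$ covers a leaf. Define real coordinates $s=(s_1,s_2)$ and a $(1,0)$-form $\theta$ by
$$z=s_1+\tau(w)s_2,\qquad \theta=ds_1+\tau\,ds_2=dz-s_2\tau'\,dw .$$
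Here $\tau$ is the holomorphic period function in the elliptic cases, $\tau=i$ on $S_M$, and $\tau=w$ on $S^+$.

These charts have the following property.

> $(*)$ In the coordinates $(w,s)$, the coefficients of any smooth tensor on $X^\circ$ are bounded on $D\times\mathbb R^2$, together with all their derivatives.

In the elliptic cases this holds by periodicity in $s$. In case (I), $\omega_{TV}$ has the unitary coframe $(dw/y,\ \sqrt y\,\theta)$ on $S_M$, and $(dw/y,\ \theta+m\,y^{-1}\log y\,dw)$ on $S^+$ for a constant $m$ [AT, §§2–3]. Its coefficients are therefore independent of $s$, and bounds on covariant derivatives give $(*)$.

### The leafwise Laplacian

In a chart, the logarithm of the density of $\Omega$ is bounded and harmonic in $z$, so it depends only on $w$. Hence the operator
$$\mathcal Lh=\frac{2\chi\wedge dd^ch}{\Omega}$$
is $h_{z\bar z}$ times a positive function of $w$. Let $P$ be the projection onto basic functions given by averaging over the fibres of $f$ with respect to $\Omega$.

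**Lemma 3.** *We have $P\mathcal L=0=\mathcal LP$, and $\mathcal L$ is an automorphism of the Fréchet space $\ker P\subset C^\infty(X^\circ)$.*

*Proof.* The operator $\mathcal L$ kills basic functions. It is formally self-adjoint with respect to $\Omega$ because $d\chi=0$, so $P\mathcal L=0$. If $\mathcal Lh=0$, then $h$ is bounded and harmonic on each leaf. It is then constant on leaves, and hence basic.

By the open mapping theorem, it remains to solve $\mathcal L\rho=h$ when $Ph=0$. In the elliptic cases, use Fourier series on the fibres. In case (I), this is [AT, Theorem 1.1 and the discussion following it]: the equation has a smooth solution whenever $h$ is $L^2$-orthogonal to $\ker\mathcal L$. That result is stated for the right-hand side associated with a Hermitian metric. For small $\delta>0$, the metric $(1-\delta h)\omega_{TV}$ gives a nonzero multiple of $h$. ∎

### The limit

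Put $a=P(2\chi\wedge\omega_0/\Omega)$, a bounded positive basic function. By Lemma 3 there is $\rho\in C^\infty(X^\circ)$ such that $\omega_F=\omega_0+dd^c\rho$ satisfies $2\chi\wedge\omega_F=a\,\Omega$. In particular $\omega_F$ is a flat metric on each leaf.

Define a basic function $v$ and the form $\omega_B$ by
$$\omega_B:=\chi+dd^cv=a^{-1}e^{v}\chi . \tag{2.1}$$
Then
$$2\,\omega_B\wedge\omega_F=e^v\Omega. \tag{2.2}$$

Equation (2.1) is a monotone semilinear elliptic equation on $\Sigma$. In case (I) it reads $1+c(v''-v')=e^v/a$ in the variable $\log y$. In cases (B) and (I), constants serve as sub- and supersolutions, so there is a unique smooth solution.

In the elliptic cases, let $V=f_*\omega_0$ be the area of the fibres. Then $a^{-1}\chi=f_*\Omega/(2V)$. In case (K), comparison of $\omega_0$ with a Kähler metric gives $c\le V\le C$. By Jensen's inequality,
$$\int_\Sigma a^{-1-\delta}\chi\le C\int_X\Big(\frac{2\chi\wedge\omega_0}{\Omega}\Big)^{-\delta}\Omega .$$
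The right side is finite for small $\delta>0$, since $\chi\wedge\omega_0/\Omega$ is comparable to $|df|^2$.

Thus $\chi+dd^cv_0=c\,a^{-1}\chi$ has a solution $v_0\in W^{2,1+\delta}(\Sigma)\subset C^0(\Sigma)$, for the appropriate $c$. The functions $v_0-C$ and $v_0+C$ are a subsolution and a supersolution of (2.1). So (2.1) has a unique solution $v\in W^{2,1+\delta}(\Sigma)$, smooth on $\Sigma^\circ$, and
$$\omega_B\ge c\chi,\qquad \omega_B/\chi\in L^{1+\delta}(\Sigma). \tag{2.3}$$

*Proof of Theorems 1(d) and 2(c).* In the elliptic cases $\omega_B=e^vf_*\Omega/(2V)$. Hence
$$\operatorname{Ric}(\omega_B)=-\omega_B+\omega_{WP}+dd^c\log V,\qquad \omega_{WP}=-dd^c\log\operatorname{Im}\tau .$$
If $\omega_0$ is Gauduchon, then $dd^cV=f_*dd^c\omega_0=0$ on $\Sigma^\circ$. Since $V$ is bounded, it is constant. Then (2.1) is Song–Tian's equation, up to adding a constant to $v$. In case (B) it gives the Kähler–Einstein metric.

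In case (I), $\omega_B=\chi$ if and only if $v$ is constant, which happens if and only if $a$ is constant. For Gauduchon metrics $a$ is constant by [AT, §4]. For $\omega_0=h\,\omega_{TV}$, the function $a$ is a constant multiple of $h$. ∎

## 3. Uniform decay of the potential

Put $\hat\omega=(1-e^{-t})\chi+e^{-t}\omega_0$. The flow is $\omega=\hat\omega+dd^c\varphi$, where
$$\dot\varphi+\varphi=\log\frac{e^t\omega^2}{\Omega},\qquad\varphi(0)=0 .$$
On $X^\circ$ define
$$\tilde\omega=(1-e^{-t})\omega_B+e^{-t}\omega_F,\qquad \psi=\varphi-(1-e^{-t})v-e^{-t}\rho .$$
Then $\omega=\tilde\omega+dd^c\psi$. Jian's Ricci potential is
$$u:=\dot\varphi+\varphi-v=\dot\psi+\psi=\log\frac{e^t\omega^2}{2\,\omega_B\wedge\omega_F}. \tag{3.1}$$
Applying $dd^c$ and $\partial_t$ to (3.1) gives
$$\operatorname{Ric}(\omega)+\omega_B=-dd^cu,\qquad(\partial_t-\Delta)u=\operatorname{tr}_\omega\omega_B-1. \tag{3.2}$$
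No torsion appears in these identities.

**Lemma 4.** *In case (K), $|\varphi|\le C$ and $c\,\Omega\le e^t\omega^2\le C\,\Omega$ on $X\times[0,\infty)$.*

*Proof.* Since $e^t\hat\omega^2\le C\Omega$, the maximum principle gives $\varphi\le C$.

Choose a Kähler metric $\omega_K\le\omega_0$. Let $\varphi_K$ be the potential of the flow starting at $\omega_K$, defined with the same $\chi$ and $\Omega$. It is uniformly bounded by [ST2, §2]. It is also a subsolution of the equation for $\varphi$. Hence $\varphi\ge\varphi_K\ge-C$.

Next, $(\partial_t-\Delta)R=|\operatorname{Ric}|^2+R\ge\frac12R^2+R$, so $R\ge-C$. Thus $U=\dot\varphi+\varphi$ satisfies $\dot U=-R-1\le C$. For $t\ge1$ this gives
$$\int_t^{t+1}U-C\le U(t)\le\int_{t-1}^tU+C .$$
Both integrals are bounded because $\varphi$ is. ∎

**Lemma 5.** *We have $\psi\to0$ locally uniformly on $X^\circ$. In cases (B) and (I), $|\psi|\le C(1+t)e^{-t}$.*

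*Proof.* Fix $0\le\delta\le\frac14$. On any compact subset of $X^\circ$ and for large $t$, the forms $\tilde\omega\pm\delta\omega_B$ are positive, and
$$\frac{e^t(\tilde\omega\pm\delta\omega_B)^2}{2\,\omega_B\wedge\omega_F}=1\pm\delta+O(e^{-t}). \tag{3.3}$$

In cases (B) and (I), take $\delta=0$. At a spatial maximum of $\pm\psi$, equations (3.1) and (3.3) give $\partial_t(\pm e^t\psi)\le C$. This proves the estimate.

In case (K), let $\ell\le0$ be a small multiple of $\log|\sigma|^2$, where $\sigma$ is a holomorphic section of a Hermitian line bundle on $\Sigma$ vanishing exactly at the critical values. By (2.3), we may assume $-dd^c\ell\le\omega_B$ on $\Sigma^\circ$. Put
$$M=1+\sup|\varphi|+\sup|v|,\qquad K_\delta=\{\delta\ell\ge-M\}\subset X^\circ\quad(\delta>0).$$
The set $K_\delta$ is compact, and $|\psi|\le M$ on it for $t\ge T_\delta$. So $Q_\pm=\pm\psi+\delta\ell$ is nonpositive on $\partial K_\delta$ for $t\ge T_\delta$.

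At an interior spatial maximum of $Q_\pm$ we have $\pm dd^c\psi\le\delta\omega_B$. After increasing $T_\delta$, (3.3) gives $\pm u\le2\delta$ there, and hence $\dot Q_\pm+Q_\pm\le2\delta$. The maximum principle yields
$$|\psi|\le\delta(2+|\ell|)+Me^{T_\delta-t}\quad\text{on }K_\delta .$$
Let $t\to\infty$ and then $\delta\to0$. ∎

## 4. From uniform decay to decay of derivatives

Fix a chart $D\times\mathbb C$ and $\alpha\in(0,1)$. Define the envelope
$$A(T)=e^{-(1-\alpha/2)T}+\sup_{t\ge T-1}\ \sup_{D\times\mathbb C}|\psi(\cdot,t)| .$$
By Lemma 5 it decreases to zero. In cases (B) and (I) it is $O(e^{-(1-\alpha/2)T})$.

For large $T$ and any $s^0\in\mathbb R^2$, put $\varepsilon=e^{-T/2}$ and $A=A(T)$. Introduce stretched coordinates
$$x=\varepsilon(s-s^0),\qquad\zeta=x_1+\tau(w)x_2,\qquad\vartheta=dx_1+\tau\,dx_2=\varepsilon\theta .$$
Since $\zeta=\varepsilon(z-s_1^0-\tau(w)s_2^0)$, the coordinates $(w,\zeta)$ are holomorphic.

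Let $Hh$ be the matrix of $dd^ch$ in the coframe $(dw,\vartheta)$. In the coordinates $(w,x)$, $H$ is a linear second-order operator with smooth coefficients, *independent of $T$ and $s^0$*.

We write $\|\cdot\|_\alpha$ and $\|\cdot\|_{2+\alpha}$ for parabolic Hölder norms in $(w,x,t)$ on cylinders
$$D'\times\{|x|<r\}\times(T-r,T],\qquad D'\Subset D,\quad r<1 .$$
Each estimate below is asserted on all such cylinders, for sufficiently large $T$. Constants may depend on the cylinder, but not on $T$ or $s^0$.

Finally, $Z^I$ denotes any product of the *unstretched* coordinate fields
$$\partial_{\operatorname{Re}w},\qquad\partial_{\operatorname{Im}w},\qquad\partial_{s_j}=\varepsilon\,\partial_{x_j},\qquad\partial_t .$$
The $w$-derivatives here are taken at fixed $s$.

**Proposition 6.** *The metric $\omega$ is uniformly equivalent to the Euclidean metric in the coordinates $(w,x)$. Moreover,*
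$$\|u\|_{2+\alpha}+\|\operatorname{tr}_\omega\omega_B-1\|_\alpha\le CA,\qquad\|Z^I\psi\|_{2+\alpha}\le C_IA\quad\text{for all }I .$$

We use the following result.

**Theorem** (Y. Wang [W, Theorem 1.1]). *Let $F(M,p,r,\xi,t)$ be continuous and nondecreasing in the real symmetric matrix $M$, for $(\xi,t)$ in the unit parabolic cylinder $Q_1$. Assume $F(0,0,0,\xi,t)=0$. Assume also that on $\{\|M\|,|p|,|r|<\delta\}$:*

- *$F$ is uniformly elliptic;*
- *$F$ is $C^1$, with bounded gradient in all variables;*
- *$\nabla_MF$ has a uniform modulus of continuity in $M$.*

*Then there are $\delta_0,C>0$, depending only on these data, the dimension and $\alpha$, with the following property. Every solution of $\dot\Psi=F(D^2\Psi,D\Psi,\Psi,\xi,t)$ on $Q_1$ with $|\Psi|\le\delta_0$ satisfies $\|\Psi\|_{C^2(Q_{1/2})}\le\delta$ and $\|\Psi\|_{C^{2,\alpha}(Q_{1/2})}\le C$, in parabolic norms.*

*Proof of Proposition 6.* Write
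$$\omega_F=i\big(q\,dw\wedge d\bar w+b\,dw\wedge\bar\theta+\bar b\,\theta\wedge d\bar w+\gamma(w)\,\theta\wedge\bar\theta\big). \tag{4.1}$$
The matrix of $\tilde\omega$ in the coframe $(dw,\vartheta)$ is $\tilde g=g_*+E$, where
$$g_*=\begin{pmatrix}\beta&0\\0&e^{T-t}\gamma\end{pmatrix},\qquad E=e^{T-t}\begin{pmatrix}\varepsilon^2(q-\beta)&\varepsilon b\\ \varepsilon\bar b&0\end{pmatrix}.$$

A function with bounded derivatives in $(w,s,t)$ has, in the variables $(w,x,t)$, gradient $O(\varepsilon^{-1})$ and $\alpha$-Hölder norm $O(\varepsilon^{-\alpha})$. By $(*)$, the matrix $E$ is $\varepsilon$ times such a function. The function $k=\log(\det\tilde g/\det g_*)$ is $\varepsilon^2$ times such a function. Therefore
$$|\nabla_{w,x,t}E|+|\nabla_{w,x,t}k|\le C,\qquad\|Z^IE\|_\alpha\le C_I\varepsilon^{1-\alpha},\qquad\|Z^Ik\|_\alpha\le C_I\varepsilon^{2-\alpha}\le C_IA. \tag{4.2}$$
Equation (3.1) becomes
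$$\dot\psi+\psi=N(\tilde g,H\psi)+k,\qquad N(G,S)=\log\frac{\det(G+S)}{\det G}. \tag{4.3}$$

**Step 1: uniform parabolicity.** Put $\Psi=2A+\psi$, so that $A\le\Psi\le3A$. Fix a smooth function $\kappa$ on $\mathbb R$ with $\kappa=0$ on $(-\infty,0]$ and $\kappa=1$ on $[1,\infty)$. Then
$$\dot\Psi=N(\tilde g,H\Psi)-\Psi+\kappa(\Psi/A)\,(2A+k). \tag{4.4}$$
Unlike (4.3), this equation has the zero function as an exact solution.

To define its right side on all jets, replace $N$ by $\max(N,-L)$, and set this equal to $-L$ when $G+S$ is not positive definite. Choose $L\ge1$ so large that $\Psi$ still solves the equation. The operator is now continuous and nondecreasing in the Hessian. It is unchanged in a fixed neighbourhood of the zero jet, so $L$ does not affect any constant.

In that neighbourhood the operator is uniformly elliptic and has bounded second derivatives in the Hessian variable. By (4.2), its gradient in all variables is uniformly bounded. In particular, its derivative in $\Psi$ is bounded by $1+C(2A+|k|)/A\le C$.

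Since $3A\to0$, Wang's theorem applies on cylinders of a fixed size once $T$ is large. Taking $\delta$ small, we obtain
$$\tfrac12g_*\le\tilde g+H\psi\le2g_*,\qquad\|\psi\|_{2+\alpha}\le C .$$

**Step 2: the Ricci potential.** We have
$$N(\tilde g,H\psi)=\operatorname{tr}(B\,H\psi),\qquad B=\int_0^1(\tilde g+rH\psi)^{-1}dr .$$
By Step 1, (4.3) is thus a linear, uniformly parabolic equation for $\psi$ with uniformly $C^\alpha$ coefficients. Since $|\psi|\le A$ and $\|k\|_\alpha\le CA$, the interior Schauder estimate gives $\|\psi\|_{2+\alpha}\le CA$.

As $\operatorname{tr}_{\tilde\omega}\omega_B=e^{-k}$, it follows that
$$\|u\|_\alpha+\|\operatorname{tr}_\omega\omega_B-1\|_\alpha\le CA .$$
So the envelope controls both the solution and the source of the heat equation in (3.2). Schauder's estimate for that equation gives $\|u\|_{2+\alpha}\le CA$.

**Step 3: higher derivatives.** Suppose $\|Z^J\psi\|_{2+\alpha}\le CA$ for all $|J|<|I|$. Applying $Z^I$ to (4.3) gives
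$$(\partial_t+1-\Delta)Z^I\psi=Z^Ik+\mathcal R_I .$$
By the chain rule, each term of $\mathcal R_I$ is a product of factors bounded in $C^\alpha$. At least one factor has one of the following two forms.

- It is a derivative of order at most two, in $(w,x)$, of some $Z^J\psi$ with $|J|<|I|$. This includes the terms coming from $[Z^I,H]$.
- It is a derivative of $N$ in $G$ alone, evaluated at $(\tilde g,H\psi)$. Since $N(G,0)\equiv0$, its norm is at most $C\|H\psi\|_\alpha$.

Hence $\|\mathcal R_I\|_\alpha\le CA$. The induction hypothesis also gives $|Z^I\psi|\le CA$. Schauder's estimate completes the induction. ∎

*Proof of Theorem 1(b).* By (3.2) and Proposition 6, at time $T$,
$$|\operatorname{Ric}+\omega_B|_\omega=|dd^cu|_\omega\le CA(T),\qquad|R+1|\le|\Delta u|+|\operatorname{tr}_\omega\omega_B-1|\le CA(T).$$
Finitely many charts cover any compact subset of $X^\circ$, and $\alpha\in(0,1)$ is arbitrary. ∎

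## 5. The expansion and the curvature

*Proof of Theorem 1(a).* All estimates in this proof are in $C^\infty_{\rm loc}(X^\circ)$. Proposition 6 gives $\psi\to0$ and $u\to0$. Since $\partial_{s_i}\partial_{s_j}=\varepsilon^2\partial_{x_i}\partial_{x_j}$, it also gives $\mathcal L\psi=O(e^{-t})$ and $\mathcal Lu=O(e^{-t})$. By Lemma 3,
$$\psi-P\psi=O(e^{-t}),\qquad u-Pu=O(e^{-t}).$$

Define a basic function $\mu_t$ by
$$\mu_t\omega_B=(1-e^{-t})\omega_B+dd^cP\psi.$$
Then $\mu_t\to1$, and
$$\omega=\mu_t\omega_B+e^{-t}\omega_F+dd^c(\psi-P\psi). \tag{5.1}$$
Insert this in (3.1), and use $\omega_B^2=0$, (2.1) and (2.2). We get
$$e^u=\mu_t\big(1+a^{-1}e^t\mathcal L\psi\big)+O(e^{-t}),$$
and so
$$e^t\mathcal L\psi=a\big(\mu_t^{-1}e^{Pu}-1\big)+O(e^{-t}).$$

The first term on the right is basic, while $P\mathcal L\psi=0$. Applying $1-P$ gives $\mathcal L\psi=O(e^{-2t})$. By Lemma 3 again, $\psi-P\psi=O(e^{-2t})$. Now (5.1) is the desired expansion. ∎

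*Proof of Theorem 2(a).* Work at time $T$, and choose $s^0$ so that the given point has $x=0$. By Theorem 1(a) and (4.1),
$$\omega=i\big(\mu_T\beta\,dw\wedge d\bar w+\gamma\,\vartheta\wedge\bar\vartheta\big)+i\varepsilon\big(b\,dw\wedge\bar\vartheta+\bar b\,\vartheta\wedge d\bar w\big)+\varepsilon^2\Xi .$$
The coefficients of $\Xi$ in the coframe $(dw,\vartheta)$ have bounded derivatives in $(w,s)$. So in the holomorphic coordinates $(w,\zeta)$, the first and third terms are bounded in $C^2$, and the second is bounded in $C^1$. Therefore
$$R_{i\bar jk\bar l}=-\partial_i\partial_{\bar j}g_{k\bar l}+g^{p\bar q}\,\partial_ig_{k\bar q}\,\partial_{\bar j}g_{p\bar l}=-\partial_i\partial_{\bar j}g_{k\bar l}+O(1).$$

An unbounded term can arise only when both derivatives fall on the argument $s=s^0+x/\varepsilon$ of $b$ or $\bar b$. At $\zeta=0$ we have $\vartheta=d\zeta$, and $x=x(w,\zeta)$ satisfies $\partial_wx=\partial_{\bar w}x=0$. Hence all components are bounded except
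$$R_{\zeta\bar\zeta w\bar\zeta}=-\varepsilon^{-1}b_{z\bar z}+O(1)$$
and its conjugate $R_{\zeta\bar\zeta\zeta\bar w}$. The metric at this point is $\operatorname{diag}(\mu_T\beta,\gamma)+O(\varepsilon)$, so
$$|\operatorname{Rm}|_\omega=\frac{\sqrt2\,|b_{z\bar z}|}{\varepsilon\sqrt{\mu_T\beta\gamma^3}}+O(1).$$

Since $\partial\omega_F=\partial\omega_0$, we may compute $\mathsf T$ from $\omega_F$. In the coordinates $(w,z)$,
$$(g_F)_{z\bar z}=\gamma(w),\qquad(g_F)_{w\bar z}=b-\gamma\tau'\,\frac{\operatorname{Im}z}{\operatorname{Im}\tau}.$$
Thus $\mathsf T-b_z$ depends only on $w$, and $\partial_{\bar z}\mathsf T=b_{z\bar z}$. This proves the formula. It also shows that $\Theta=\lim e^{-t/2}|\operatorname{Rm}|$ is independent of the chart. ∎

*Proof of Theorem 2(b).* The number $\partial_{\bar z}\mathsf T(p)$ depends linearly and continuously on $\omega_0$. This gives openness.

For density, choose a smooth function $h$ supported in a small coordinate ball about $p$, with $h_{z\bar z\bar z}(p)\ne0$. Put $\xi=ih\,dw$. The real $(1,1)$-form $\bar\partial\xi+\partial\bar\xi$ is $dd^c$-closed. Its $w\bar z$ coefficient is $-h_{\bar z}$, and its $z\bar z$ coefficient is zero.

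So if $\omega_0$ is Gauduchon and $\delta$ is small, then $\omega_0+\delta(\bar\partial\xi+\partial\bar\xi)$ is a Gauduchon metric. This perturbation changes $\partial_{\bar z}\mathsf T(p)$ by $-\delta h_{z\bar z\bar z}(p)$. ∎

## 6. Diameter and Gromov–Hausdorff convergence

Near the singular fibres we need a lower bound on the relative volume of balls. We use an auxiliary Monge–Ampère equation in the spirit of [GPSS], a collapsing version of Sun's torsion estimate [Su], and Carron's iteration [C].

Let $\nu=\Omega/\int_X\Omega$. Write $d_t$ for the distance of $\omega(t)$, and $B_t(p,r)$ for its balls.

**Proposition 7.** *In case (K), $\nu(B_t(p,r))\ge c\,r^8$ for all $p\in X$, $t\ge1$ and $0<r\le1$.*

*Proof.* With $\omega_K\le\omega_0$ as in Lemma 4, consider the Kähler forms $\chi_t=\frac12(\chi+e^{-t}\omega_K)$. They satisfy
$$\hat\omega-\chi_t\ge\tfrac12e^{-t}\omega_0,\qquad\int_X\chi_t^2\ge ce^{-t}.$$
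We use the uniform estimate of [EGZ, DP]. If $F>0$ is smooth with $\int F\,d\nu=1$ and $\|F\|_{L^2(\nu)}\le2$, then Yau's solution of
$$(\chi_t+dd^c\Phi)^2=\Big(\int_X\chi_t^2\Big)F\nu,\qquad\chi_t+dd^c\Phi>0,\qquad\sup\Phi=0,$$
satisfies $|\Phi|\le C$, independently of $t$ and $F$.

Put $m(r)=\nu(B_t(p,r))$, $m=m(r)$, and $\xi=(3r/4-d_t(p,\cdot))_+$. Choose a smooth function $0\le\kappa\le1$, supported in $B_t(p,r)$ and equal to $1$ on $\operatorname{supp}\xi$. Take
$$F=\frac{1+m^{-1/2}\kappa}{\int(1+m^{-1/2}\kappa)\,d\nu}.$$
Then $\|F\|_{L^2(\nu)}\le2$, and $F\ge\frac12m^{-1/2}$ on $\operatorname{supp}\xi$.

The function $h=\Phi-\varphi$ is uniformly bounded. By the arithmetic–geometric mean inequality and Lemma 4, on $\operatorname{supp}\xi$ we have
$$\begin{aligned}\Delta h&=\operatorname{tr}_\omega(\chi_t+dd^c\Phi)+\operatorname{tr}_\omega(\hat\omega-\chi_t)-2\\ &\ge c\,m^{-1/4}+\tfrac12e^{-t}\operatorname{tr}_\omega\omega_0-2 .\end{aligned} \tag{6.1}$$

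The middle term controls the torsion. Indeed, $d\omega=e^{-t}d\omega_0$. If $\lambda_1,\lambda_2$ are the eigenvalues of $\omega$ with respect to $\omega_0$, then $\lambda_1\lambda_2\ge ce^{-t}$ by Lemma 4. Therefore
$$|d\omega|_\omega^2\le\frac{Ce^{-2t}}{\lambda_1\lambda_2}\Big(\frac1{\lambda_1}+\frac1{\lambda_2}\Big)\le Ce^{-t}\operatorname{tr}_\omega\omega_0. \tag{6.2}$$

For $\Lambda>0$, integrate $\Lambda^{-1}\xi^2\,dd^c(e^{\Lambda h})\wedge\omega$ by parts. With all norms taken with respect to $\omega$, (6.2) gives
$$\begin{aligned}\int\xi^2e^{\Lambda h}\big(\Delta h+\Lambda|\partial h|^2\big)\,\omega^2&\le C\int e^{\Lambda h}\big(\xi|\nabla\xi|+\xi^2|d\omega|\big)|\partial h|\,\omega^2\\&\le\int e^{\Lambda h}\Big(|\nabla\xi|^2+\tfrac12\xi^2e^{-t}\operatorname{tr}_\omega\omega_0+C_1\xi^2|\partial h|^2\Big)\omega^2 .\end{aligned}$$
Here $C_1$ does not depend on $\Lambda$. Choose $\Lambda=C_1$ and use (6.1). Since $h$ is bounded and $e^t\omega^2$ is comparable to $\nu$, we obtain
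$$m^{-1/4}\int\xi^2\,d\nu\le C\int(|\nabla\xi|^2+\xi^2)\,d\nu\le Cm .$$

As $\xi\ge r/4$ on $B_t(p,r/2)$, this gives $m(r/2)\le Cr^{-2}m(r)^{5/4}$. Equivalently, $Y(r)=r^{-8}m(r)$ satisfies
$$Y(r/2)\le C_2\,Y(r)^{5/4}.$$
If $Y(r)<C_2^{-4}$, then $Y(2^{-j}r)$ is decreasing in $j$. This is impossible, because at a fixed time $m(r')$ is comparable to $(r')^4$ as $r'\to0$. Hence $Y(r)\ge C_2^{-4}$. ∎

*Proof of Theorem 1(c).* Let $d_B$ be the length metric on $\Sigma^\circ$ induced by $\omega_B$. In case (I) it is obtained by restricting $\omega_B$ to the $y$-direction. Over any compact set $\Sigma'\subset\Sigma^\circ$, the following hold uniformly as $t\to\infty$.

1. The map $f$ increases lengths by a factor of at most $1+o(1)$. This follows from $\omega_B\le(\operatorname{tr}_\omega\omega_B)\,\omega$ and Proposition 6.
2. Every path in $\Sigma'$ has a lift whose length is at most $1+o(1)$ times its own. To see this, use $\omega(t)\to\omega_B$ and a fixed horizontal distribution. In case (I), choose the distribution inside the kernel of $d\operatorname{Re}w$.
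3. The $d_t$-diameters of the fibres tend to zero.

In the elliptic cases, (3) is immediate from Theorem 1(a). In case (I), fix $\delta>0$. By density of the leaves and compactness, there is $L$ such that every leafwise $\omega_0$-ball of radius $L$ is $\delta$-dense in its fibre. Since $\omega(t)\le C\omega_0$, the fibres then have diameter at most $CLe^{-t/2}+C\delta$. This gives (3).

These three facts prove the theorem in cases (B) and (I).

In case (K), Proposition 7 bounds the number of disjoint unit balls, and hence the diameter. By (2.3), the $d_B$-distance functions have gradients uniformly bounded in $L^{q}(\Sigma,\chi)$ for some $q>2$. Points are removable for such functions, so Morrey's inequality and (2.3) give
$$c\,d_\chi\le d_B\le C\,d_\chi^{\,1-2/q}.$$
The completion of $(\Sigma^\circ,d_B)$ is therefore homeomorphic to $\Sigma$.

Let $L(r)$ be the $\omega_B$-length of the coordinate circle of radius $r$ about a critical value. Since $\omega_B$ has finite area, Cauchy–Schwarz gives $\int_0L(r)^2\,dr/r<\infty$. Thus $\liminf_{r\to0}L(r)=0$.

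Given $0<\delta<1$, we can now choose open discs $D_1,\dots,D_n$ about the $n$ critical values, with disjoint closures, such that:

- each disc has $d_B$-diameter and boundary length less than $\delta$;
- $\nu\big(f^{-1}(\bigcup D_j)\big)<c\,\delta^8$, with $c$ as in Proposition 7.

Put $\Sigma'=\Sigma\setminus\bigcup D_j$ and $X'=f^{-1}(\Sigma')$. Then $\Sigma'$ is $\delta$-dense in $(\Sigma,d_B)$. By Proposition 7, $X'$ is $\delta$-dense in $(X,d_t)$ for all $t\ge1$.

Any path in $\Sigma$ with endpoints in $\Sigma'$ can be rerouted inside $\Sigma'$. When it first meets some $\overline{D_j}$, follow $\partial D_j$ to the point where the path last lies in $\overline{D_j}$, and continue. Each disc is used at most once, so the added arcs have total length at most $n\delta$.

Let $p,p'\in X'$. Reroute the projection of a minimizing $d_t$-geodesic and use (1). This gives
$$d_B(f(p),f(p'))\le(1+o(1))\,d_t(p,p')+n\delta .$$
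Reroute an almost minimizing $d_B$-path and use (2) and (3). This gives
$$d_t(p,p')\le(1+o(1))\big(d_B(f(p),f(p'))+n\delta\big)+o(1).$$
Hence $\limsup_{t\to\infty}d_{GH}\big((X,d_t),(\Sigma,d_B)\big)\le(n+2)\delta$. Since $\delta$ is arbitrary, the proof is complete. ∎

## References

[AT] D. Angella, V. Tosatti, *Leafwise flat forms on Inoue–Bombieri surfaces*, J. Funct. Anal. 285 (2023); arXiv:2106.16141.

[C] G. Carron, *Inégalités isopérimétriques de Faber–Krahn et conséquences*, Sémin. Congr. 1, Soc. Math. France (1996).

[DP] J.-P. Demailly, N. Pali, *Degenerate complex Monge–Ampère equations over compact Kähler manifolds*, Internat. J. Math. 21 (2010).

[EGZ] P. Eyssidieux, V. Guedj, A. Zeriahi, *A priori $L^\infty$-estimates for degenerate complex Monge–Ampère equations*, Int. Math. Res. Not. (2008).

[FTWZ] S. Fang, V. Tosatti, B. Weinkove, T. Zheng, *Inoue surfaces and the Chern–Ricci flow*, J. Funct. Anal. 271 (2016).

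[GPSS] B. Guo, D. H. Phong, J. Song, J. Sturm, *Diameter estimates in Kähler geometry*, Comm. Pure Appl. Math. 77 (2024).

[GTZ] M. Gross, V. Tosatti, Y. Zhang, *Collapsing of abelian fibered Calabi–Yau manifolds*, Duke Math. J. 162 (2013).

[J] W. Jian, *Convergence of scalar curvature of Kähler–Ricci flow on manifolds of positive Kodaira dimension*, Adv. Math. 371 (2020).

[L] Y. Li, *Strominger–Yau–Zaslow conjecture for Calabi–Yau hypersurfaces in the Fermat family*, Acta Math. 229 (2022).

[Sa] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. Partial Differential Equations 32 (2007).

[ST1] J. Song, G. Tian, *The Kähler–Ricci flow on surfaces of positive Kodaira dimension*, Invent. Math. 170 (2007).

[ST2] J. Song, G. Tian, *Bounding scalar curvature for global solutions of the Kähler–Ricci flow*, Amer. J. Math. 138 (2016).

[STZ] J. Song, G. Tian, Z. Zhang, *Collapsing behavior of Ricci-flat Kähler metrics and long time solutions of the Kähler–Ricci flow*, preprint (2019).

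[Su] H. Sun, *Convergence of the Chern–Ricci flow on complex minimal surfaces of general type*, arXiv:2605.22347.

[SW] M. Sherman, B. Weinkove, *The continuity equation, Hermitian metrics and elliptic bundles*, arXiv:1809.08710.

[TW] V. Tosatti, B. Weinkove, *The Chern–Ricci flow*, arXiv:2107.12928.

[TWY] V. Tosatti, B. Weinkove, X. Yang, *Collapsing of the Chern–Ricci flow on elliptic surfaces*, Math. Ann. 362 (2015).

[W] Y. Wang, *Small perturbation solutions for parabolic equations*, Indiana Univ. Math. J. 62 (2013); arXiv:1111.5888.
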